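\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\W}{\mathrm{W}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[A converse to the regularity theory of parabolic systems]{A converse to the regularity theory of linear parabolic systems with measurable coefficients}
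\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35K40, 35B65. Secondary: 35J47, 42B30.}
\keywords{Parabolic systems, complex coefficients, higher integrability, singular solutions, div-curl products}

\begin{document}

\begin{abstract}
In $n\ge2$ space dimensions, every function whose spatial gradient and flux belong to $\L^p$ for some $p>2$ is the sum of two weak solutions to homogeneous, uniformly parabolic scalar equations with complex coefficients. Together with the known higher integrability of the gradient, this determines exactly which functions occur locally as components of solutions to linear parabolic systems with measurable coefficients. The method also writes every real function in the Hardy space as a sum of two div-curl products.

\medskip
\noindent\textsc{R\'esum\'e.} En dimension d'espace $n\ge2$, toute fonction dont le gradient spatial et le flux sont dans $\L^p$ pour un $p>2$ est la somme de deux solutions faibles d'\'equations scalaires homog\`enes, uniform\'ement paraboliques, \`a coefficients complexes. Cela caract\'erise localement les composantes des solutions de syst\`emes paraboliques lin\'eaires \`a coefficients mesurables. La m\'ethode permet aussi d'\'ecrire toute fonction r\'eelle de l'espace de Hardy comme somme de deux produits div-rot.
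\end{abstract}

\maketitle

\section{Introduction}

We ask how regular a weak solution to a linear parabolic equation or system
\begin{equation}\label{eq1}
 \partial_t u-\div_x A(t,x)\nabla_x u=0
\end{equation}
must be when $A$ is only known to be measurable, bounded and elliptic. Here $(t,x)$ ranges over a cylinder in $\R\times\R^n$, and $u$ and $\nabla_xu$ are locally square-integrable.

For one equation with real coefficients, solutions are H\"older continuous by Nash's theorem~\cite{Nash}. For complex coefficients and for systems the question has been approached from two sides. Giaquinta--Struwe~\cite{GS} proved that $\nabla_xu\in\L^p_\loc$ for some $p>2$. Ne\v cas--\v Sver\'ak~\cite{NS} obtained local boundedness in time with values in $\L^p_\loc$, and Auscher--Bortz--Egert--Saari~\cite{ABES} improved this to H\"older continuity. In the other direction, discontinuous solutions to complex equations are due to Frehse--Meinel~\cite{FM} for $n\ge3$, to Mooney~\cite{Mo1,Mo2} for $n=2$, and to Auscher--Egert--Kosmala~\cite{AEK} for $n=1$. The self-similar examples of \cite{Mo2,AEK} show that certain integrability exponents cannot be improved; see also \cite{BMV}. Such examples exclude one property at a time and do not tell whether other properties remain to be found. For instance, Mooney asks in \cite[Sec.~5]{Mo2} how large the set of discontinuities can be when $n=2$.

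We settle the general question for $n\ge2$ by proving a converse to the theorem of Giaquinta and Struwe.

\begin{thm}\label{thm:main}
Let $n\ge2$, $p>2$, and let $\Omega\subset\ree$ be open. Suppose that $v\in\L^2_\loc(\Omega;\IC)$ satisfies
\begin{equation}\label{eq:class}
 \nabla_xv\in\L^p(\Omega)\quad\text{and}\quad\partial_tv=\div_xF\quad\text{for some }F\in\L^p(\Omega).
\end{equation}
Then $v=u_1+u_2$, where each $u_i$ is a weak solution in $\Omega$ to a scalar equation \eqref{eq1} with complex coefficients $A_i$. The ellipticity constants depend only on $n$ and $p$.
\end{thm}

Every component of a solution to a system satisfies \eqref{eq:class} locally for some $p>2$, with $F$ taken from $A\nabla_xu$. So a vector space of functions on a subcylinder contains the restrictions of all solutions, for all ellipticity constants, exactly when it contains those of all functions of this kind. In this sense there is no further regularity theorem to be found, and one complex equation is already as bad as any system. The coefficients cannot be taken real, by Nash's theorem, and $p=2$ is impossible by \cite{GS}. One summand does not suffice, because a compactly supported solution vanishes.

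\subsection{Strategy of the proof}

A function $u$ solves some equation \eqref{eq1} as soon as $\partial_tu=\div_x\sigma$ for a flux $\sigma$ whose \emph{dissipation} $\Re(\sigma\cdot\overline{\nabla_xu})$ dominates $|\sigma|^2+|\nabla_xu|^2$. This viewpoint is familiar from the elliptic examples of Sou\v cek~\cite{So} and John--Mal\'y--Star\'a~\cite{JMS}, and from \cite{IS}. The condition is stable under perturbations that are pointwise small compared to $|\nabla_xu|$. Hence it suffices to find one solution whose gradient majorizes a given function $h\in\L^p$ almost everywhere.

We build it level by level, moving dissipation to the sets where $h$ is large. Since $p>2$, these sets are so sparse that little has to be taken from their surroundings. In Section~\ref{sec:cube} we construct a piecewise affine map $U$ into $\R^2=\IC$ whose gradient has rank two almost everywhere in a cube. For such a map, the dissipation can be redistributed at will in space by a divergence-free change of the flux. This is where we need $n\ge2$ and complex values. In Section~\ref{sec:local} we insert copies of $U$ that grow from a point and shrink back to a point. Their amplitudes store energy and so move dissipation in time. The interaction with all earlier levels is cancelled exactly, which is why a single complex function can carry infinitely many levels.

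The new flux is a singular integral of rough data and may be large where $h$ is small. It must therefore be majorized too. We do this in Section~\ref{sec:major} by a fixed point argument at each level.

Several ingredients have well-known ancestors. The level sets and Whitney balls come from the atomic decomposition~\cite{St}. Layers with geometrically growing slopes recall Semmes' embeddings for $A_1$ weights~\cite{Se}, piecewise affine maps with zero boundary values are standard in convex integration~\cite{MS}, and the fixed point is in the spirit of Rubio de Francia's algorithm~\cite{RdF}.

\subsection{Main results}

For $n\ge2$ we prove the following.
\begin{enumerate}
\item Every function in $\L^p$, $p>2$, is majorized by the gradient of a solution to a scalar equation (Theorem~\ref{thm:major}).
\item Components of solutions to systems, and sums of two solutions to scalar equations, are locally characterized by \eqref{eq:class} (Theorem~\ref{thm:char}).
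\item There are solutions to scalar equations that are essentially unbounded on every open set (Corollary~\ref{cor:nowhere}). This answers Mooney's question.
\item The time slices of sums of two solutions are the functions with some positive Sobolev regularity (Corollary~\ref{cor:trace}).
\end{enumerate}
The stationary version of the construction gives two more results.
\begin{enumerate}
\setcounter{enumi}{4}
\item Every function in $\W^{1,p}$, $p>2$, is the sum of two solutions to complex elliptic equations (Theorem~\ref{thm:ell}). This is a converse to Meyers' theorem~\cite{Me}.
\item Every real function in the Hardy space $\mathcal H^1(\R^n)$, or in $\L^q(\R^n)$ with $1<q<\infty$, is a sum of two div-curl products (Theorem~\ref{thm:fact}).
\end{enumerate}
Representations as in (vi) by infinite sums are due to Coifman--Lions--Meyer--Semmes~\cite{CLMS} for $\mathcal H^1$ and, for Jacobians in $\L^q$, to Hyt\"onen~\cite{Hy}. We are not aware of an earlier bound on the number of terms. We do not decide whether one term suffices, which is the question raised in \cite{CLMS}.

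Our method does not cover $n=1$, and the ellipticity constants it produces are far from optimal. The best exponent for given ellipticity is a different problem; see \cite{Beur} for recent work in the elliptic case.

\section{Notation and basic definitions}

From now on $n\ge2$, and $\nabla$ and $\div$ act in the variable $x$. We identify $\IC$ with $\R^2$ and $\IC^n$ with $\R^{2\times n}$, and write $\sigma:\xi$ for the real inner product, so that $\sigma:\xi=\Re(\sigma\cdot\overline\xi)$.

\subsection{Weak solutions and pairs}

The coefficients of a system of $m$ equations are bounded measurable functions with values in $\mathcal L(\IC^{mn})$ such that $\Re(A\xi\cdot\overline\xi)\ge\lambda|\xi|^2$ for some $\lambda>0$. An equation is \emph{scalar} if $m=1$. A weak solution satisfies $u,\nabla u\in\L^2_\loc$ and \eqref{eq1} in the sense of distributions. We shall use that then $\nabla u\in\L^p_\loc$ for some $p>2$, see \cite{GS} or \cite[Thm.~8.2]{ABES}. The second reference assumes only a G\aa rding inequality, so our characterizations hold for that larger class as well.

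A \emph{pair} $(u,\sigma)$ consists of functions with $u,\nabla u,\sigma\in\L^2_\loc$ and $\partial_tu=\div\sigma$. Unless stated otherwise, $u$ is $\IC$-valued and defined on $\ree$.

\begin{lem}\label{lem:coef}
Let $(u,\sigma)$ be a pair, with $u$ valued in $\IC^m$, and suppose that for some $c\in(0,1/2)$,
\begin{equation}\label{eq:cone}
 \sigma:\nabla u\ge c\,(|\sigma|^2+|\nabla u|^2)\quad\text{a.e.}
\end{equation}
Then $u$ is a weak solution to a system \eqref{eq1} whose ellipticity constants depend only on $c$.
\end{lem}

\begin{proof}
By \eqref{eq:cone} we have $|\nabla u-\sigma|\le k|\nabla u+\sigma|$ with $k=\sqrt{1-2c}$. Let $S$ be the complex linear map that sends $\nabla u+\sigma$ to $\nabla u-\sigma$ and vanishes on the orthogonal complement. Then $\|S\|\le k$, and $A:=(1+S)^{-1}(1-S)$ is bounded and satisfies $A\nabla u=\sigma$. For every $\xi$ we have $\xi-A\xi=S(\xi+A\xi)$. Hence $|\xi|\le|\xi+A\xi|$ and
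\[
 4\Re(A\xi\cdot\overline\xi)\ge(1-k^2)|\xi+A\xi|^2\ge(1-k^2)|\xi|^2.\qedhere
\]
\end{proof}

\subsection{Whitney balls and maximal functions}\label{sec:whitney}

Balls $B(z,r)\subset\ree$ refer to the metric $d((t,x),(t',x'))=\max(|t-t'|^{1/2},|x-x'|_\infty)$. We write $M$ for the uncentered maximal operator and $M_sf=(M|f|^s)^{1/s}$.

Let $O$ be open and of finite measure. By Vitali's lemma there are balls $B_j=B(z_j,\rho_j)$ with $\rho_j=\frac18d(z_j,O^c)$ such that the $\frac1{16}B_j$ cover $O$ and the $\frac1{80}B_j$ are disjoint. We call them the \emph{Whitney balls} of $O$. The radii of two intersecting balls differ by a factor of at most $2$, so each ball meets fewer than $N=N(n)$ others. We assign colours $1,\dots,N$ so that balls of the same colour are disjoint.

\begin{lem}\label{lem:max}
There is $C=C(n)$ with the following properties.
\begin{enumerate}
\item If $f=0$ off $O$ and $\fint_{B_j}|f|\le1$ for all $j$, then $Mf\le C$ off $O$.
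\item If $Mf\le1$ off $O$, then $\fint_{B_j}|f|\le C$ and $|B_j\cap\{Mf>\mu\}|\le C\mu^{-1}|B_j|$ for all $j$ and $\mu\ge C$.
\end{enumerate}
\end{lem}

\begin{proof}
If a ball $B$ meets $O^c$, then every $B_j$ that meets $B$ lies in $3B$. Bounded overlap gives (i). For (ii), note that $9B_j$ meets $O^c$, so $\int_{3B_j}|f|\le C|B_j|$. If $B$ meets $B_j$ and has radius at least $\rho_j$, then $11B$ meets $O^c$ and $\fint_B|f|\le C$. All other balls that meet $B_j$ lie in $3B_j$, and we apply the weak type $(1,1)$ bound to $f\one_{3B_j}$.
\end{proof}

\section{A div-curl equation on the cube}\label{sec:cube}

Let $K=(-1,1)^n$. Functions on subsets of $\R^n$ are extended by zero, and divergences are taken in all of $\R^n$.

\begin{prop}\label{prop:cube}
There are a Lipschitz map $U:\R^n\to\R^2$ and a bounded field $\Phi$, both vanishing outside $K$, with $\div\Phi=U$ and $\int|U|^2=2$, and a linear operator $R$, bounded from $\L^s(K;\R)$ to $\L^s(K;\R^{2\times n})$ for all $1<s<\infty$, such that
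\[
 Rf:\nabla U=f\quad\text{a.e.\ in }K,\qquad \div Rf=-\tfrac12\Big(\int f\Big)U.
\]
\end{prop}

We use Bogovski\u\i's operator \cite[Sec.~III.3]{Ga}. For a bounded convex domain $\Delta$, it is a linear map $\mathcal B_\Delta$ from functions of mean zero in $\L^s(\Delta)$ to $\W^{1,s}_0(\Delta;\R^n)$, independent of $s\in(1,\infty)$, with $\div\mathcal B_\Delta f=f$ and $\|\nabla\mathcal B_\Delta f\|_s\le C\|f\|_s$. The constant depends only on $n$, $s$ and the ratio of diameter to inradius.

\begin{proof}
\textbf{Step 1: The map $U$.} Let $\delta$ be the distance to $\partial K$. Subdividing Whitney cubes, we obtain a locally finite triangulation of $K$ in which the diameter and inradius of each simplex are comparable to the values of $\delta$ on it. Each vertex has a bounded number of neighbours.

Enumerate the vertices $v$ and choose the values $U(v)$ successively in the disc of radius $\delta(v)$ about $0$. We require $U(v)$ to be at distance at least $c\delta(v)$ from $U(v')$ for every earlier neighbour $v'$, and from the line through $U(v')$ and $U(v'')$ whenever $v$ spans a triangle with earlier vertices $v',v''$. For small $c=c(n)$ the excluded discs and strips do not cover the disc, so this is possible.

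Extend $U$ affinely to the simplices. Then $|U|\le C\delta$ and $|\nabla U|\le C$, so the extension by zero is Lipschitz. Edges are mapped to segments of comparable length, and triangles to triangles of comparable area. Consequently, with a new constant $c>0$:
\begin{itemize}
\item on each simplex, both singular values of the matrix $P=\nabla U$ are at least $c$;
\item on each $(n-1)$-dimensional face $F$, the tangential gradient $P_F$ satisfies $|P_F|\ge c$.
\end{itemize}
Pick two vertices $v_0,v_1$ that are not neighbours, and let $U(v_0)$ vary while $U(v_1)$ is determined by the condition $\int U=0$. If $U(v_0)$ avoids finitely many lines, no triangle degenerates. Only finitely many simplices are affected, so the bounds above persist with other constants. We normalize $\int|U|^2=2$ and put $\Phi=\mathcal B_KU$, componentwise. It is bounded by the Sobolev embedding.

\medskip
\noindent\textbf{Step 2: One simplex.} Let $\psi=(\psi^l_{ij})$, $l=1,2$, be antisymmetric in $i,j$. The field $(\mathcal C\psi)^l_i=\sum_j\partial_j\psi^l_{ij}$ is divergence free. For a constant matrix $P$ with rows $P^1,P^2$,
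\[
 \mathcal C\psi:P=\div(L_P\psi),\qquad (L_P\psi)_j:=\sum_{l,i}\psi^l_{ij}P^l_i.
\]
A vector $\xi$ orthogonal to the range of $L_P$ satisfies $P^1\wedge\xi=P^2\wedge\xi=0$. So $L_P$ maps onto $\R^n$ when $P$ has rank two, and for the matrices of Step~1 it has uniformly bounded right inverses $L_P^{-1}$. If $f$ has mean zero on a simplex $\Delta$, then $\sigma=\mathcal C(L_P^{-1}\mathcal B_\Delta f)$ is divergence free and supported in $\Delta$, with $\sigma:\nabla U=f$ and $\|\sigma\|_s\le C\|f\|_s$.

\medskip
\noindent\textbf{Step 3: Crossing the faces.} Let $F$ be the common face of $\Delta$ and $\Delta'$, with unit normal $\nu$ pointing out of $\Delta$. Choose a smooth $\phi_F$ supported in the interior of $\Delta\cup\Delta'$ with $\int_F\phi_F=1$ and $|\nabla\phi_F|\le C|\Delta|^{-1}$. Put
\[
 (\psi_F)^l_{ij}=\phi_F|P_F|^{-2}\big((P_F)^l_i\nu_j-(P_F)^l_j\nu_i\big),\qquad\sigma_F=\mathcal C\psi_F.
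\]
For the gradient $P$ on either side we have $L_P\psi_F\cdot\nu=\phi_F$. Thus $\sigma_F:\nabla U$ has integral $1$ over $\Delta$ and $-1$ over $\Delta'$.

Now let $f$ have mean zero on $K$. Put $X=\mathcal B_Kf$ and $m_F=\int_FX\cdot\nu$. The trace inequality gives $|m_F|\le C\int_\Delta(|\nabla X|+|X|/\delta)$. By Hardy's inequality, $\sigma=\sum_Fm_F\sigma_F$ converges in $\L^s$ and $\|\sigma\|_s\le C\|f\|_s$. The field $\sigma$ is divergence free, and by the divergence theorem $f-\sigma:\nabla U$ has mean zero on every simplex. Adding the fields of Step~2 for this remainder, we obtain a divergence-free $R_0f$ with $R_0f:\nabla U=f$ and $\|R_0f\|_s\le C\|f\|_s$.

Finally, $\int\Phi:\nabla U=-2$. So for arbitrary $f$, with $\beta=-\frac12\int f$, we may define $Rf=\beta\Phi+R_0(f-\beta\,\Phi:\nabla U)$.
\end{proof}

\section{Local modifications of a pair}\label{sec:local}

We fix $s\in(2,\infty)$. Constants in this section depend only on $n$ and $s$.

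\subsection{One diamond}

For $|t|<1$ let $r=r(t)=\sqrt{1-|t|}$ and $y=x/r$. The \emph{diamond} $D=\{(t,x):|t|<1,\ y\in K\}$ lies between the balls $B':=B(0,\frac12)$ and $B(0,1)$. On $D$ we put
\[
 V(t,x)=rU(y),\qquad\Psi(t,x)=rr'\big((n+1)\Phi(y)-U(y)\otimes y\big),
\]
and we extend both by zero. Since $|rr'|=1/2$, the fields $\nabla V$ and $\Psi$ are bounded. Moreover
\[
 \partial_tV=r'(U-y\cdot\nabla U)(y)=\div\Psi,\qquad\tfrac12\int|V|^2\,dx=r^{n+2}.
\]
We let $R$ act on each time slice of $D$ after rescaling it to $K$. Then $Rf:\nabla V=f$ on $D$, and $\div Rf(t,\cdot)$ is a multiple of $V(t,\cdot)$. For a bounded field $G$ we write $G:R$ for the operator $f\mapsto G:Rf$. We choose $\eps\in(0,1/2)$ so small that $|G|\le\eps$ implies $\|G:R\|\le1/8$ on $\L^s$ and on $\L^{2s}$ of every slice, also after complexification.

Given a bounded function $a$ on $B'$, put
\begin{equation}\label{eq:omega}
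 \omega=\frac{n+2}{2^{n+1}}\sgn(t)\one_D+\Big(a-\fint_{B'}a\Big)\one_{B'}.
\end{equation}
For $|G|\le\eps$ on $D$, $\sigma\in\L^s(D)$ and $|\alpha-1|\le3/4$ we define the \emph{update}
\begin{equation}\label{eq:update}
\begin{split}
 \widetilde G&=G+\alpha\nabla V,\qquad\widetilde\sigma=\sigma+\alpha\Psi+\sigma',\\
 \sigma'&=R(\alpha+G:R)^{-1}\big(\omega-\alpha\,\sigma:\nabla V-\alpha\,\Psi:\widetilde G\big).
\end{split}
\end{equation}
It changes nothing outside $D$. It acts on each time slice separately, so $\alpha$ may depend on $t$. By construction,
\begin{equation}\label{eq:exact}
 \sigma':\widetilde G=\omega-\alpha\,\sigma:\nabla V-\alpha\,\Psi:\widetilde G,\qquad\text{hence}\qquad\widetilde\sigma:\widetilde G=\sigma:G+\omega.
\end{equation}
The right choice of $\alpha(t)$ makes the update preserve pairs.

\begin{lem}\label{lem:diamond}
After decreasing $\eps$, the following holds. Let $(u,\sigma)$ be a pair with $|\nabla u|\le\eps$ on $D$ and $\sigma\in\L^s(D)$. Let $a\ge0$ be bounded with $\fint_{B'}a\le\eps$. Then there is $\alpha:(-1,1)\to[\frac34,\frac54]$ such that $\widetilde u=u+\alpha V$ and the field $\widetilde\sigma$ from \eqref{eq:update} with $G=\nabla u$ form a pair.
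\end{lem}

\begin{proof}
Put
\[
 b(t)=r^{-n-2}\int u\cdot V\,dx,\qquad e(t)=-r^{-n-2}\int_{-1}^t\!\int\omega\,dx\,dt'.
\]
Since $V=\div(r^2\Phi(y))$, we have $|b|\le C\eps$. The first term of \eqref{eq:omega} contributes exactly $1$ to $e$. The second contributes only for $|t|<1/4$, and at most $C\eps$. Thus the equation $\alpha^2+b\alpha=e$ has a root with $|\alpha-1|\le C\eps\le1/4$. It satisfies
\begin{equation}\label{eq:energy}
 \alpha\int u\cdot V\,dx+\frac{\alpha^2}2\int|V|^2\,dx=-\int_{-1}^t\!\int\omega\,dx\,dt'.
\end{equation}
The function $V$ is locally Lipschitz for $|t|<1$, so it can be used to test the equation $\partial_tu=\div\sigma$. This gives
\[
 \frac d{dt}\int u\cdot V=-\int\sigma:\nabla V-\int\Psi:\nabla u,\qquad\frac d{dt}\,\frac12\int|V|^2=-\int\Psi:\nabla V.
\]
In particular $b$ and $\alpha$ are locally absolutely continuous. Write $\div\sigma'=\beta(t)V$. Differentiating \eqref{eq:energy} and using \eqref{eq:exact}, we find for almost every $t$ that
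\[
 \alpha'\int V\cdot\widetilde u=-\int\big(\omega-\alpha\,\sigma:\nabla V-\alpha\,\Psi:\nabla\widetilde u\big)=-\int\sigma':\nabla\widetilde u=\beta\int V\cdot\widetilde u.
\]
As $\int V\cdot\widetilde u=r^{n+2}(b+2\alpha)>0$, we get $\beta=\alpha'$. Hence $\partial_t(\alpha V)=\div(\alpha\Psi+\sigma')$ for $|t|<1$. This identity extends to $\ree$, because $\alpha V\to0$ uniformly as $|t|\to1$ and $\alpha\Psi+\sigma'\in\L^s(D)$.
\end{proof}

By parabolic scaling, the same construction is available in any ball $B(z,\rho)$ and with any \emph{amplitude} $\lambda>0$. Functions are then multiplied by $\lambda\rho$, gradients and fluxes by $\lambda$, and $a,\omega$ by $\lambda^2$.

\subsection{One layer}

The next proposition performs the update on all Whitney balls of an open set. The new flux depends nonlinearly on $a$, through the functions $\alpha$. The point is that it has a majorant with Lipschitz dependence on $a$.

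\begin{prop}\label{prop:layer}
There are $\eta\in(0,1)$ and $C$ with the following property. Let $O$ be open of finite measure, with Whitney balls $B_j$. Let $(u,\sigma)$ be a pair with $|\nabla u|\le\eta$ and $(\fint_{B_j}|\sigma|^s)^{1/s}\le T$ for all $j$, where $T\ge1$. Then there are nonnegative functions $g$ and $\cN a$, for $a\in\L^\infty(O)$, that vanish off $O$ and satisfy
\begin{equation}\label{eq:gN}
\begin{gathered}
 \Big(\fint_{B_j}g^s\Big)^{1/s}\le CT,\qquad\Big(\fint_{B_j}(\cN a)^s\Big)^{1/s}\le C\|a\|_\infty,\\
 \|\cN a-\cN a'\|_{2s}\le C\|a-a'\|_{2s}.
\end{gathered}
\end{equation}
Moreover, for every bounded $a\ge0$ with $\fint_{B_j}a\le\eta$ for all $j$, there is a pair $(\widetilde u,\widetilde\sigma)$ such that $(\widetilde u,\nabla\widetilde u,\widetilde\sigma)=(u,\nabla u,\sigma)$ a.e.\ off $O$, while a.e.\ on $O$,
\begin{equation}\label{eq:layer}
\begin{gathered}
 |\widetilde u-u|\le C|O|^{1/(n+2)},\qquad|\nabla\widetilde u|\le1,\qquad|\widetilde\sigma|\le g+\cN a,\\
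 \widetilde\sigma:\nabla\widetilde u\ge\sigma:\nabla u+a-\tfrac12.
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: Construction.} Let $L=\|\nabla U\|_\infty$. Fix $\theta\le1/2$ with $8L\theta\le\eps$, put $\lambda_i=\theta^{N+1-i}$, and let $\eta=2^{-n-2}\eps\lambda_1^2$. We carry out $N$ rounds. In round $i$ we update, with amplitude $\lambda_i$, on the diamonds of all balls $B_j$ of colour $i$, using the restriction of $a$ to $\frac12B_j$. These diamonds are disjoint. As long as all parameters satisfy $|\alpha_j|\le2$, the gradient before round $i$ is bounded by
\begin{equation}\label{eq:small}
 \eta+2L\sum_{i'<i}\lambda_{i'}\le\eta+4L\theta\lambda_i\le\eps\lambda_i,
\end{equation}
and after the last round by $\eta+4L\theta\le1$. Also $\fint_{B_j/2}a\le\eps\lambda_i^2$. So Lemma~\ref{lem:diamond} applies on each ball and provides functions $\alpha_j(t)$ with $|\alpha_j-1|\le1/4$.

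In each round the $\L^s$ averages of the flux over the Whitney balls stay bounded. Hence the increments are summable in $\L^s(O)$ and we obtain a pair $(\widetilde u,\widetilde\sigma)$. The bound for $\widetilde u-u$ holds because $\rho_j\le C|O|^{1/(n+2)}$. The balls $\frac12B_j$ cover $O$ and $a\ge0$, so \eqref{eq:omega} and \eqref{eq:exact} show that on $O$,
\[
 \widetilde\sigma:\nabla\widetilde u-\sigma:\nabla u\ge a-(\tfrac12+\eps)\sum_{i=1}^N\lambda_i^2\ge a-\tfrac12.
\]

\medskip
\noindent\textbf{Step 2: The majorant.} Run the same $N$ rounds of formula \eqref{eq:update}, starting from $(\nabla u,\sigma)$, but with an arbitrary $a\in\L^\infty(O)$ and with \emph{constant} parameters $\alpha_j=1+\zeta_j$, where $|\zeta_j|<3/4$. Here we complexify $\R^{2\times n}$, extend the product ``$:$'' bilinearly and allow complex $\zeta_j$. The results need not be pairs, but \eqref{eq:small} still holds and all updates are defined. The fields $G$ no longer depend on $a$. So the final flux has the form $X(\zeta)+Y(\zeta)a$, where $Y(\zeta)$ is linear.

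Let $I_j$ be the set of indices $i$ such that $B_i$ can be reached from $B_j$ in at most $N$ steps between intersecting balls. The sets $I_j$ have bounded cardinality and bounded overlap, and the balls with indices in $I_j$ have comparable radii. On $B_j$, the final flux depends only on the data on $B_i$ and the parameters $\zeta_i$ with $i\in I_j$. By the Neumann series it is holomorphic in these parameters, and for $|\zeta_i|\le1/2$ and $q\in\{s,2s\}$,
\[
 \|X(\zeta)\|_{\L^s(B_j)}\le CT|B_j|^{1/s},\qquad\|Y(\zeta)a\|_{\L^q(B_j)}\le C\sum_{i\in I_j}\|a\|_{\L^q(B_i)}.
\]
Let $X_\gamma$ and $Y_\gamma a$ be the Taylor coefficients at $\zeta=0$, indexed by finitely supported multi-indices $\gamma$. By Cauchy's estimates they obey the same bounds with an extra factor $2^{|\gamma|}$. They vanish on $B_j$ unless $\gamma$ is supported in $I_j$. On $O$ we define
\[
 g=\sum_\gamma4^{-|\gamma|}|X_\gamma|,\qquad\cN a=\sum_\gamma4^{-|\gamma|}|Y_\gamma a|.
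\]
The sum of $2^{-|\gamma|}$ over all $\gamma$ supported in $I_j$ is $2^{\#I_j}$, and $|\cN a-\cN a'|\le\cN(a-a')$. This yields \eqref{eq:gN}.

Once $a$ is given, the updates act on each time slice separately. For almost every $t$, the slice of the flux is therefore a holomorphic function of $\zeta$ whose Taylor coefficients are the slices of $X_\gamma+Y_\gamma a$. The flux $\widetilde\sigma(t,\cdot)$ of Step~1 is the value of this function at $\zeta_j=\alpha_j(t)-1$. Since $|\alpha_j(t)-1|\le1/4$, we get $|\widetilde\sigma|\le g+\cN a$.
\end{proof}

\section{Solutions with a prescribed lower bound for the gradient}\label{sec:major}

The following result is the core of the paper. By Lemma~\ref{lem:coef}, the function $u$ in it is a weak solution to a scalar equation on $\ree$.

\begin{thm}\label{thm:major}
Let $2<p<\infty$. There are $c,C>0$, depending only on $n$ and $p$, such that for every $h\in\L^p(\ree)$ there is a pair $(u,\sigma)$ with
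\[
 \sigma:\nabla u\ge c\,(|\sigma|^2+|\nabla u|^2)\qquad\text{and}\qquad|\nabla u|\ge|h|\qquad\text{a.e.}
\]
Outside an open set $O_0$ of finite measure, $u$ is a fixed multiple of $x_1$ and $\sigma$ is constant, and $\|\nabla u\|_{\L^p(O_0)}\le C\|h\|_p$.
\end{thm}

\begin{proof}
Fix exponents $2<p_0<p<s$, let $\eta$ be as in Proposition~\ref{prop:layer}, and put $H=M_{p_0}h$. Then $\|H\|_p\le C\|h\|_p$. The number $\Lambda\ge1/\eta$ will be chosen large depending on $n$ and $p$. Constants $C$ do not depend on it.

\medskip
\noindent\textbf{Step 1: The induction hypothesis.} We construct pairs $(u_k,\sigma_k)$ and open sets $O_0\supset O_1\supset\cdots$ of finite measure such that
\begin{enumerate}
\item[(a)] $|\nabla u_k|\le\eta\Lambda^k$ a.e.;
\item[(b)] $H\le\Lambda^k$ and $M_s\sigma_k\le\Lambda^{k+2}$ off $O_k$;
\item[(c)] $\sigma_k:\nabla u_k\ge\Lambda^{2k}$ a.e.\ on $O_k$.
\end{enumerate}
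Passing from $k$ to $k+1$ will change the pair only on $O_k$, and we shall have
\begin{gather}
 \sigma_{k+1}:\nabla u_{k+1}\ge\tfrac12\Lambda^{2k}\quad\text{a.e.\ on }O_k,\label{eq:keep}\\
 |O_{k+1}|\le|\{H>\Lambda^{k+1}\}|+C\Lambda^{-s}|O_k|.\label{eq:meas}
\end{gather}
We start with $u_0=\eta x_1$, $\sigma_0=\eta^{-1}e_1$ and $O_0=\{H>1\}$.

\medskip
\noindent\textbf{Step 2: The fixed point.} Suppose that level $k$ has been constructed. Dividing $u_k$, $\sigma_k$ and $h$ by $\Lambda^k$, we may assume $k=0$ in (a)--(c), and we drop the index. By (b) and Lemma~\ref{lem:max}, Proposition~\ref{prop:layer} applies with $T=C\Lambda^2$ and yields $g$ and $\cN$. Put $g_1=g+|\sigma|$ and
\[
 \mathcal A=\{a\in\L^{2s}(O):0\le a\le\Lambda^2\}.
\]
For $a\in\mathcal A$, the bounds \eqref{eq:gN} and Lemma~\ref{lem:max}(i) give $M_sg_1+M_s\cN a\le C\Lambda^2$ off $O$. For large $\Lambda$ the sets
\[
 E_1=\{H>\Lambda\},\qquad E_2=\{M_sg_1>\Lambda^3/2\},\qquad E_3(a)=\{M_s\cN a>\Lambda^3/4\}
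\]
are thus contained in $O$. Lemma~\ref{lem:max}(ii) gives, for each Whitney ball of $O$,
\begin{equation}\label{eq:sparse}
 |E_1\cap B_j|\le C\Lambda^{-p_0}|B_j|,\qquad|(E_2\cup E_3(a))\cap B_j|\le C\Lambda^{-s}|B_j|.
\end{equation}
Let $\Theta(y)=\min\{1,(4y-1)_+\}$ and consider the map
\[
 a\longmapsto\Lambda^2\max\big\{\one_{E_1\cup E_2},\ \Theta(\Lambda^{-3}M_s\cN a)\big\}
\]
of $\mathcal A$ into itself. The operator $M_s$ is sublinear and bounded on $\L^{2s}$. So by \eqref{eq:gN} this map has Lipschitz constant at most $C/\Lambda$, and for large $\Lambda$ it has a fixed point $a$.

This function vanishes outside $E_1\cup E_2\cup E_3(a)$ and equals $\Lambda^2$ on the open set
\[
 \widetilde O=E_1\cup E_2\cup\{M_s\cN a>\Lambda^3/2\}\subset O.
\]
By \eqref{eq:sparse}, and because $p_0>2$, we have for large $\Lambda$
\[
 \fint_{B_j}a\le C\Lambda^{2-p_0}\le\eta\qquad\text{for all }j.
\]

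\medskip
\noindent\textbf{Step 3: The next level.} Let $(\widetilde u,\widetilde\sigma)$ be the pair that Proposition~\ref{prop:layer} associates with this $a$. We check that together with $\widetilde O$ it satisfies (a)--(c) at level $1$. First, $|\nabla\widetilde u|\le1\le\eta\Lambda$. Next, $|\widetilde\sigma|\le g_1+\cN a$ almost everywhere, so $M_s\widetilde\sigma\le\Lambda^3$ and $H\le\Lambda$ off $\widetilde O$. Finally, (c) and \eqref{eq:layer} give $\widetilde\sigma:\nabla\widetilde u\ge a+\frac12$ on $O$. This proves both \eqref{eq:keep} and (c) at the new level. Summing \eqref{eq:sparse} over $j$ gives \eqref{eq:meas}.

\medskip
\noindent\textbf{Step 4: The limit.} We also require $C\Lambda^{p-s}\le1/2$. From now on $\Lambda$ is fixed and constants may depend on it. By \eqref{eq:meas},
\begin{equation}\label{eq:sum}
 \sum_{k\ge0}\Lambda^{kp}|O_k|\le2\sum_{k\ge0}\Lambda^{kp}|\{H>\Lambda^k\}|\le C\|h\|_p^p.
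\end{equation}
By \eqref{eq:gN} and \eqref{eq:layer}, the increments of $u_k$, $\nabla u_k$ and $\sigma_k$ have $\L^2$ norms $O(\Lambda^k|O_k|^{1/2})$. These are summable since $p>2$. Thus $(u_k,\sigma_k)$ converges to a pair $(u,\sigma)$.

Almost every point of $O_0$ lies in one of the sets $O_k\setminus O_{k+1}$. There $(\nabla u,\sigma)=(\nabla u_{k+1},\sigma_{k+1})$, so by (a), (b) and \eqref{eq:keep},
\[
 |\nabla u|\le\Lambda^{k+1},\qquad|\sigma|\le\Lambda^{k+3},\qquad|h|\le\Lambda^{k+1},\qquad\sigma:\nabla u\ge\tfrac12\Lambda^{2k}.
\]
This gives \eqref{eq:cone} with $c=\Lambda^{-6}/4$, and also
\[
 |\nabla u|\ge\tfrac12\Lambda^{k-3}\ge\tfrac12\Lambda^{-4}|h|.
\]
Off $O_0$ the pair is $(u_0,\sigma_0)$ and $|h|\le1$, so \eqref{eq:cone} and $|\nabla u|\ge\frac12\Lambda^{-4}|h|$ hold there too. The $\L^p$ bound follows from \eqref{eq:sum}. It remains to multiply the pair by $2\Lambda^4$.
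\end{proof}

\section{The class of all weak solutions}

Theorem~\ref{thm:main} follows from the next proposition by writing $v=(w+v)+(-w)$.

\begin{prop}\label{prop:absorb}
Let $p>2$, and let $v\in\L^2_\loc(\Omega;\IC^m)$ satisfy \eqref{eq:class}. Then there is a $\IC$-valued function $w$ such that, in $\Omega$,
\begin{enumerate}
\item $w+\theta v^l$ solves a scalar equation for every $\theta\in[-1,1]$ and $1\le l\le m$;
\item $(v,w)$ solves a system of $m+1$ equations.
\end{enumerate}
All ellipticity constants depend only on $n$ and $p$.
\end{prop}

\begin{proof}
Let $(w,\sigma)$ be given by Theorem~\ref{thm:major} for $h=\frac6c(|\nabla v|+|F|)\one_\Omega$, and put $S^2=|\sigma|^2+|\nabla w|^2$. Then $|\nabla v|+|F|\le cS/6$, and therefore
\[
 (\sigma+\theta F^l):\nabla(w+\theta v^l)\ge\tfrac c2S^2,\qquad\sigma:\nabla w+F:\nabla v\ge\tfrac c2S^2.
\]
In both cases the sum of the squares of flux and gradient is at most $4S^2$. We conclude by Lemma~\ref{lem:coef}.
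\end{proof}

\begin{thm}\label{thm:char}
For $v\in\L^2_\loc(\Omega;\IC^m)$ the following are equivalent, each being required on every cylinder compactly contained in $\Omega$.
\begin{enumerate}
\item $v$ satisfies \eqref{eq:class} for some $p>2$.
\item Each component of $v$ is a sum of two weak solutions to scalar equations.
\item $v$ consists of the first $m$ components of a weak solution to a system of $m+1$ equations.
\item Each component of $v$ is a finite sum of components of weak solutions to systems of arbitrary size.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition~\ref{prop:absorb}, (i) implies (ii) and (iii). Each of these implies (iv). If (iv) holds on a slightly larger cylinder, then (i) follows from the higher integrability of $\nabla u$, and hence of $A\nabla u$, for each of the solutions involved.
\end{proof}

Counterexamples now come from comparing function spaces, and they can be made to fail everywhere at once. Recall that weak solutions are continuous in time with values in $\L^2_\loc$, so their time slices are well defined.

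\begin{cor}\label{cor:nowhere}
Let $q>2$ and $\kappa\in(0,1)$. There is a weak solution $u$ to a scalar equation on $\ree$ such that for every bounded open interval $I$, every ball $Q\subset\R^n$ and every rational $t$,
\[
 \nabla u\notin\L^q(I\times Q),\qquad u(t,\cdot)\notin\L^q(Q),\qquad u\notin\mathrm C^\kappa(I;\L^2(Q)).
\]
In particular, $u$ is essentially unbounded on every nonempty open subset of $\ree$.
\end{cor}

\begin{proof}
Let $\mathcal X_p$ be the Banach space of all $(v,F)$ with $v,\nabla v,F\in\L^p(\ree)$ and $\partial_tv=\div F$. It contains $(\div\psi,\partial_t\psi)$ for every test vector field $\psi$. Fix such a $\psi$ with $\div\psi(0,\cdot)\ne0$, and rescale $v=\div\psi$ parabolically to a ball of radius $\rho\le1$ about a given point, keeping its height. The norm in $\mathcal X_p$ is then comparable to $\rho^{(n+2)/p-1}$. The three norms in the statement are at least constant multiples of $\rho^{(n+2)/q-1}$, $\rho^{n/q}$ and $\rho^{n/2-2\kappa}$. All three exponents are less than $n/2$, and hence less than $(n+2)/p-1$ for a suitable $p>2$.

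For this $p$, each of the three norms is unbounded on the unit ball of $\mathcal X_p$. It is also lower semicontinuous, so by Baire's theorem it is finite only on a meagre set. It suffices to treat countably many $I$ and $Q$, so there is $(v,F)\in\mathcal X_p$ for which all the norms are infinite. Take $w$ from Proposition~\ref{prop:absorb}. Each norm of $w+\theta v$ is finite for at most one $\theta$. Hence $u=w+\theta v$ has the required properties for all but countably many $\theta\in[-1,1]$. If $u$ were essentially bounded on $I\times Q$, then by continuity in time so would be all its slices with $t\in I$.
\end{proof}

\begin{cor}\label{cor:trace}
Let $f\in\L^2(\R^n)$ have compact support. There are weak solutions $u_1,u_2$ to scalar equations on $\ree$ with $f=u_1(0,\cdot)+u_2(0,\cdot)$ if and only if $f\in\mathrm H^\kappa(\R^n)$ for some $\kappa>0$.
\end{cor}

\begin{proof}
By the trace method of real interpolation \cite{BL}, the slices at $t=0$ of the functions in $\L^p(\R;\W^{1,p})\cap\W^{1,p}(\R;\W^{-1,p})$ form the Besov space $\mathrm B^{1-2/p}_{p,p}(\R^n)$. After multiplication by a cut-off function, $u_1+u_2$ belongs to this intersection for some $p>2$. A compactly supported element of $\mathrm B^{1-2/p}_{p,p}$ lies in $\mathrm H^\kappa$ for $\kappa<1-2/p$. This proves necessity.

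Conversely, $\mathrm H^\kappa\subset\mathrm B^{1-2/p}_{p,p}$ for $p>2$ close to $2$. So $f$ is the slice of a compactly supported $v$ with $\nabla v\in\L^p$ and $\partial_tv=f_0+\div F_0$, where $f_0,F_0\in\L^p$ have compact support. Since $p>n/(n-1)$, the field $\nabla\Delta_x^{-1}f_0$ is in $\L^p$. Thus $v$ satisfies \eqref{eq:class} and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Elliptic equations and div-curl products}

We now drop the time variable. Balls are cubes in $\R^n$, and a pair satisfies $\div\sigma=0$. The update takes a simpler form.

\begin{lem}\label{lem:stat}
Let $(u,\sigma)$ be a pair with $|\nabla u|\le\eps$ on $K$ and $\sigma\in\L^s(K)$, and let $\omega\in\L^s(K)$ have mean zero. Then
\[
 \widetilde u=u+U,\qquad\widetilde\sigma=\sigma+R(1+\nabla u:R)^{-1}(\omega-\sigma:\nabla U)
\]
form a pair, and $\widetilde\sigma:\nabla\widetilde u=\sigma:\nabla u+\omega$.
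\end{lem}

\begin{proof}
The identity is algebraic, as in \eqref{eq:exact}. We have $\div(\widetilde\sigma-\sigma)=\beta U$ for a constant $\beta$. Testing with $\widetilde u$ gives
\[
 -\beta\int U\cdot\widetilde u=\int\omega-\int\sigma:\nabla U=0.
\]
Since $\int U\cdot\widetilde u=2-\int\Phi:\nabla u>0$ for small $\eps$, we get $\beta=0$.
\end{proof}

\begin{thm}\label{thm:ell}
Let $p>2$. Theorem~\ref{thm:major} holds for $h\in\L^p(\R^n)$ with a time-independent pair. Every $v\in\W^{1,p}(\Omega;\IC)$, where $\Omega\subset\R^n$ is open, is the sum of two weak solutions to scalar equations $\div A_i(x)\nabla u_i=0$, with ellipticity constants depending only on $n$ and $p$.
\end{thm}

\begin{proof}
In the proof of Proposition~\ref{prop:layer}, replace Lemma~\ref{lem:diamond} by Lemma~\ref{lem:stat} with $\omega=(a-\fint_{K/2}a)\one_{K/2}$. All parameters $\alpha_j$ equal $1$, so we may take $g=|X(0)|$ and $\cN a=|Y(0)a|$. The exponent $1/(n+2)$ in \eqref{eq:layer} becomes $1/n$. The proofs of Theorem~\ref{thm:major} and of Proposition~\ref{prop:absorb}, with $F=0$, are unchanged.
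\end{proof}

Lemma~\ref{lem:stat} prescribes the change of $\sigma:\nabla u$ exactly and requires no smallness of $\omega$. This leads to our last result. We write $\mathcal H^q=\L^q$ for $q>1$.

\begin{thm}\label{thm:fact}
Let $1\le q<\infty$ and let $f\in\mathcal H^q(\R^n)$ be real-valued. There are real functions $u^1,u^2$ and real divergence-free vector fields $\sigma^1,\sigma^2$ such that
\[
 f=\sigma^1\cdot\nabla u^1+\sigma^2\cdot\nabla u^2,\qquad\|\sigma\|_{2q}^2+\|\nabla u\|_{2q}^2\le C(n,q)\|f\|_{\mathcal H^q}.
\]
In particular, for $n=2$, $f$ is the sum of the Jacobians of two maps in $\dot\W^{1,2q}(\R^2;\R^2)$.
\end{thm}

\begin{proof}
Take $s=4q$ and a large $\Lambda\ge1/\eta$. Let $f^*$ be the grand maximal function of $f$, so that $\|f^*\|_q\le C\|f\|_{\mathcal H^q}$. For $k\in\IZ$ let $O_k=\{f^*>\Lambda^{2k}\}$, with Whitney cubes $B_{k,j}$.

We recall the construction behind the atomic decomposition \cite[Ch.~III, \S2]{St}. Let $\chi_{k,j}$ be the usual partition of unity on $O_k$, subordinate to the cubes $\frac18B_{k,j}$. Put $b_{k,j}=(f-c_{k,j})\chi_{k,j}$ and
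\[
 \omega_{k,j}=b_{k,j}-\sum_i\big(b_{k+1,i}\chi_{k,j}-c_{k,j,i}\chi_{k+1,i}\big),
\]
where the constants are chosen so that $b_{k,j}$ and each summand have mean zero. The functions $\omega_{k,j}$ are supported in $B_{k,j}$, have mean zero and are bounded by $C\Lambda^{2k+2}$. Moreover $\sum_{|k|\le\ell}\sum_j\omega_{k,j}\to f$ in distributions as $\ell\to\infty$.

Fix $\ell$ and put $(u_k,\sigma_k)=(0,0)$ for $k\le-\ell$. For $k=-\ell,\dots,\ell$ we pass from $(u_k,\sigma_k)$ to $(u_{k+1},\sigma_{k+1})$ by $N$ rounds of Lemma~\ref{lem:stat} on the cubes $B_{k,j}$, with amplitudes $\Lambda^k\lambda_i$ and data $\omega_{k,j}$. By \eqref{eq:small} and induction this is possible, and $|\nabla u_{k+1}|\le\Lambda^k\le\eta\Lambda^{k+1}$. For $k>\ell$ we change nothing. The final pair $(u,\sigma)$ satisfies
\[
 \sigma:\nabla u=\sum_{|k|\le\ell}\sum_j\omega_{k,j},\qquad|\nabla u|\le C\sum_k\Lambda^k\one_{O_k}\le C(f^*)^{1/2}.
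\]
For the flux we have, with $C$ independent of $\Lambda$,
\[
 \|\sigma_{k+1}\|_s\le C\big(\|\sigma_k\|_s+\Lambda^{k+2}|O_k|^{1/s}\big).
\]
We fix $\Lambda$ with $C\Lambda^{-1/2}\le1/2$ and let constants depend on it. The numbers $y_k=\Lambda^{-k/2}\|\sigma_k\|_s$ then satisfy
\[
 y_{k+1}\le\tfrac12y_k+C(\Lambda^{2qk}|O_k|)^{1/s},\qquad\text{so}\qquad\sum_ky_k^s\le C\sum_k\Lambda^{2qk}|O_k|.
\]
Off $O_k$ we have $\sigma=\sigma_k$. By Chebyshev's inequality,
\[
 \|\sigma\|_{2q}^{2q}\le C\sum_k\Lambda^{2qk}|\{|\sigma|>\Lambda^k\}|\le C\sum_k\big(\Lambda^{2qk}|O_k|+y_k^s\big)\le C\|f^*\|_q^q.
\]
These bounds do not depend on $\ell$. Along a subsequence, $\sigma$ and $\nabla u$ converge weakly in $\L^{2q}$, and by the div-curl lemma the product of the limits is $f$. For $n=2$, divergence-free fields are rotated gradients, which gives the last assertion.
\end{proof}

\end{document}
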